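# First-order convergence of JKO schemes for general costs on compact manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the JKO scheme converges in Wasserstein distance at the optimal rate $O(\tau)$ on every compact Riemannian manifold, with or without boundary, for general transport costs whose mixed Hessian on the diagonal gives the metric. The result covers Fokker–Planck, porous medium and aggregation–diffusion equations with data of finite Fisher information. It needs no Ma–Trudinger–Wang condition, no symmetry or global twist of the cost, no sign on the curvature and no convexity of the boundary. We also show that the rate cannot follow from the abstract theory of gradient flows: the order $1/2$ estimate of Muratori and Savaré is sharp, already on smooth surfaces.

## 1. Introduction

### 1.1 Setting

Let $(M,g)$ be a compact connected smooth Riemannian manifold of dimension $n$, with smooth and possibly empty boundary. Let $d$ be its distance and $W_2$ the Wasserstein distance. We identify absolutely continuous measures with their densities. We assume the following of the cost.

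**(C)** The function $c:M\times M\to[0,\infty)$ is Lipschitz, vanishes exactly on the diagonal, is smooth near the diagonal, and satisfies $-c_{x^iy^j}(x,x)=g_{ij}(x)$.

By compactness $c\asymp d^2$. Examples are $d^2/2$ on a closed manifold, $|x-y|^2/2$ on any smooth bounded domain or compact submanifold of Euclidean space, and the Bregman divergence of a smooth uniformly convex function. Write $\mathcal T_c$ for the optimal transport cost.

Fix $m\ge1$, a smooth potential $V$ and a smooth symmetric kernel $w$. Let $U(r)=r\log r-r$ if $m=1$, and $U(r)=r^m/(m-1)$ if $m>1$. Put
$$F(\rho)=\int U(\rho)+\int V\rho+\frac12\iint w(x,y)\rho(x)\rho(y),\qquad V[\rho]=V+\int w(\cdot,y)\rho(y).$$
The JKO scheme [JKO] with cost $c$, as proposed by Rankin and Wong [RW], is
$$\rho_k\in\operatorname*{argmin}_{\rho}\Big\{F(\rho)+\frac1\tau\mathcal T_c(\rho,\rho_{k-1})\Big\}.\tag{1}$$
Minimizers exist by the direct method, and any choice is allowed. The limit equation is
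$$\partial_t\nu=\Delta\nu^m+\operatorname{div}(\nu\nabla V[\nu]),\qquad\text{with no flux through }\partial M.\tag{2}$$

The Fisher information is $I(\rho)=\int|\nabla\rho^m|^2/\rho$ if $\rho^m\in W^{1,1}$, and $+\infty$ otherwise. A *solution* of (2) on $[0,t_*]$ is a narrowly continuous curve of probability densities, bounded if $m>1$, such that $\int_0^{t_*}I(\nu_t)\,dt<\infty$ and, distributionally in $t$,
$$\frac{d}{dt}\int\phi\,\nu_t=-\int\langle\nabla\phi,\nabla\nu_t^m+\nu_t\nabla V[\nu_t]\rangle\qquad\text{for all }\phi\in C^\infty(M).$$

### 1.2 Previous results

* **General costs.** For $m=1$ and $w=0$, Rankin and Wong [RW] prove weak convergence without a rate, under global twist, nondegeneracy and $c$-convexity assumptions. They ask whether these can be relaxed, whether other equations can be treated, and whether the Ma–Trudinger–Wang condition would give a rate. Aubin-Frankowski, Sodini and Stefanelli [AFSS] bound the cost between scheme and flow by $O(\tau)$, which is order $1/2$ in distance, for symmetric costs under a cross-convexity assumption.
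* **Order one.** Ambrosio, Gigli and Savaré [AGS, Chapter 4] prove the optimal rate $O(\tau)$ for data of finite slope, extending Hilbert space results such as [NSV]. In Wasserstein space their hypothesis is verified through generalized geodesics, on $\mathbb R^n$ and its convex subsets. Léger, Todeschi and Vialard [LTV] construct such curves under nonnegative cross-curvature. This is stronger than the weak Ma–Trudinger–Wang condition and, for $d^2$, forces nonnegative sectional curvature. Laschos [La] obtains order one on certain two-dimensional cones.
* **Order one half.** Muratori and Savaré [MS] prove the rate $O(\sqrt\tau)$ for every gradient flow satisfying an evolution variational inequality (EVI). For a convex functional $\phi$ their bound is $\sqrt{t\tau}\,|\partial\phi|(x_0)$.

To my knowledge, order $1/2$ was the best rate known on a general closed manifold, even for the heat equation with $c=d^2/2$. I know of no $W_2$ rate for general costs satisfying (C), or on non-convex domains.

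### 1.3 New results

**Theorem 1.** Assume (C), and let $t_*>0$ and $R\ge1$. There is a constant $C$, depending only on $(M,g),c,m,V,w,t_*,R$, with the following property. Let $0<\tau\le1$, let $(\rho_k)$ satisfy (1), and let $\nu$ solve (2) on $[0,t_*]$. If $m>1$, assume $\rho_0\le R$ and $\nu\le R$. Then
$$\max_{k\tau\le t_*}W_2(\rho_k,\nu_{k\tau})\le C\Big(W_2(\rho_0,\nu_0)+\tau\sqrt{1+I(\rho_0)}\Big).\tag{3}$$
If $I(\rho_0)<\infty$, there is exactly one solution with $\nu_0=\rho_0$, and it satisfies $\nu\le C$ when $m>1$. The scheme therefore converges to it at rate $O(\tau)$.

The order is optimal. Take $M=[-10,10]$, $c=(x-y)^2/2$, $m=2$, $V=x^2/2$ and $w=0$. Let $\bar\rho$ be the minimizer of $F$, and $\rho_0=\bar\rho(\cdot-1)$. Splitting off the mean in $F$ and in $W_2^2$ gives $\rho_k=\bar\rho(\cdot-(1+\tau)^{-k})$, while $\nu_t=\bar\rho(\cdot-e^{-t})$. The error at time $1$ is asymptotic to $\tau/(2e)$.

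For the Fokker–Planck equation the estimate is uniform in time. At positive times, finite entropy, which is the hypothesis of [RW], is enough.

**Corollary 2.** Let $m=1$, $w=0$ and $\nu_0=\rho_0$. Put $E_0=1+F(\rho_0)-\min F$. Then for every $t_0>0$,
$$\sup_{k\ge0}W_2(\rho_k,\nu_{k\tau})\le C\tau\sqrt{1+I(\rho_0)},\qquad \sup_{k\tau\ge t_0}W_2(\rho_k,\nu_{k\tau})\le C(t_0)E_0\,\tau .$$

The constant in (3) depends on the smooth geometry. The next theorem shows that no first-order estimate can depend only on the convexity constant and the initial slope, as the estimates of [AGS] and [MS] do.

**Theorem 3.** There is an absolute constant $c_*>0$ such that the following holds for every integer $k\ge16$ and $\tau=1/k$.

(a) There are a complete smooth metric on $\mathbb R^2$, a smooth geodesically convex $V$ with $|\nabla V|\le1$, and a point $x_0$, such that every sequence $x_j\in\operatorname{argmin}\{V+d^2(\cdot,x_{j-1})/2\tau\}$ satisfies
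$$d(x_k,x(1))\ge c_*\sqrt\tau .$$
Here $x(t)$ is the gradient flow of $V$ from $x_0$.

(b) There are a complete smooth metric $g$ on $\mathbb R^2$, a smooth $V$ with $\mathrm{Ric}+\nabla^2V\ge-g$, and a density $\rho_0\in C_c^\infty$, such that the classical JKO scheme for the Fokker–Planck equation satisfies
$$W_2(\rho_k,\nu_1)\ge c_*\sqrt\tau\,\big(1+\|\nabla\log\rho_0+\nabla V\|_{L^2(\rho_0)}\big).$$

Thus the exponent $1/2$ in [MS] is sharp, both for convex functions on surfaces and for heat flows on $\mathrm{RCD}(K,\infty)$ spaces. We do not prove rates in the noncompact case of [RW].

### 1.4 Method

Consider the heat equation in flat space. The optimal map from $\rho_k$ to $\rho_{k-1}$ is $T=\mathrm{id}+\tau\nabla\log\rho_k$. The interpolation by $T_s=(1-s)\mathrm{id}+sT$ solves a diffusion equation exactly, with diffusion matrix $DT_s$ in place of the identity. This perturbation increases $W_2^2$ at a rate which is *quadratic* in $DT-I$. The same quadratic quantity is dissipated by the Fisher information along the scheme, so its time integral is $O(\tau^2)$. Both estimates follow from one matrix inequality, Lemma 6, which has enough slack to absorb the errors due to curvature, cost and boundary.

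Several ingredients have antecedents:

* Jacobians of transport maps appear as diffusion matrices in [Fa], and the coercive dissipation of $W_2$ is used in [BGG].
* Section 4 is a quantitative form of the five gradients inequality and its use for Fisher information [DMSV, DS]. It includes a discrete form of the quartic inequality of [LV].
* Making the boundary convex by a conformal change is due to Wang [Wa]; see also [LS].
* The $L^1$ contraction of a JKO step is due to Jacobs, Kim and Tong [JKT].

## 2. Tools

Until Section 6, constants $C$ and $O(\cdot)$ depend only on the data listed in Theorem 1. Tangent spaces at nearby points are identified by $g$-parallel transport. For a semiconvex function, $\nabla^2$ is the almost everywhere defined Alexandrov Hessian. Divergences of expressions involving its gradient are computed pointwise by the chain rule.

Besides Kantorovich duality we use four standard facts.

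**(F1)** [AGS, Lemma 5.5.3] Let $T$ be injective and approximately differentiable on a set of full $\rho$-measure. Then $T_\#\rho$ has a density if and only if $\det DT\ne0$ $\rho$-a.e. In that case the density at $T(x)$ is $\rho(x)/|\det DT(x)|$.

**(F2)** [Mc, CMS] On a complete manifold, the quadratic optimal plan between compactly supported densities is induced by an almost everywhere injective map. This map avoids the cut locus almost everywhere and satisfies the Jacobian equation of (F1).

**(F3)** [AGS, Theorem 8.2.1] A narrowly continuous solution of the continuity equation with finite kinetic energy is the law of a random absolutely continuous integral curve of its velocity field. We apply this after embedding $M$ in a Euclidean space.

**(F4)** Let $f$ be Lipschitz and semiconvex near a compact set. Convolution in charts and a partition of unity give smooth functions $f_j$ on that set with $\nabla^2f_j$ uniformly bounded below, and with $\nabla f_j\to\nabla f$ and $\nabla^2f_j\to\nabla^2f$ a.e. Up to a uniform $o(1)$, $\nabla f_j(x)$ is an average of values of $\nabla f$ at points within $o(1)$ of $x$.

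### 2.1 An auxiliary metric

Suppose $\partial M\ne\emptyset$. Let $h$ be smooth, negative in the interior, and equal to $-d(\cdot,\partial M)$ near $\partial M$. There $g=dh^2+g_h$. Attach the cylinder $\partial M\times[0,\infty)$ with coordinate $h$, and extend $g_h$ smoothly so that it is constant for large $h$. This gives a complete manifold $N$ with $M=\{h\le0\}$.

Fix $\lambda>0$ so large that $\partial_h(e^{2\lambda h}g_h)>0$ for $h\ge0$, and put
$$\hat g=e^{2\lambda h}g,\qquad\Psi=\tfrac12\hat d^{\,2},$$
where $\hat d$ is the distance of $\hat g$. If $\partial M=\emptyset$, take $N=M$, $h\equiv-1$ and $\lambda=0$. In both cases $\Psi\asymp d^2$ and $|\nabla h|^2\ge1-C|h|$ on $M$. Unhatted operations always refer to $g$.

**Lemma 4.** Minimizing $\hat g$-geodesics between points of $M$ stay in $M$. If $f(y)=\max_{z\in M}\{-\tilde f(z)-\Psi(y,z)\}$ for a continuous $\tilde f$, then on $\{h\le1\}$ the function $f$ is $C$-Lipschitz and $C$-semiconvex, and
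$$\langle\nabla f,\nabla h\rangle\le C|h|-C^{-1}|\nabla f|^2\quad\text{a.e.}\tag{4}$$

*Proof.* The Lipschitz and semiconvexity bounds are inherited from $-\Psi(\cdot,z)$. The other claims are trivial if $\partial M=\emptyset$.

For $a\ge0$, replacing the coordinate $h$ by $\min(h,a)$ strictly shortens any curve that leaves $\{h\le a\}$. So these sets are $\hat g$-convex.

Let $f$ be differentiable at $y$. Let $\gamma:[0,1]\to N$ be a minimizing $\hat g$-geodesic from $y$ to a maximizer $z$, and put $\xi=\dot\gamma(0)$. Then $\nabla f(y)=e^{2\lambda h(y)}\xi$, $|\xi|\le C$, and $h(\gamma(t))\le\max(h(y),0)$.

By the choice of $\lambda$, the Hessian $\hat\nabla^2h$ is positive definite on $T\partial M$. Hence $\hat\nabla^2h(\xi,\xi)\ge C^{-1}|\xi|^2-C\,dh(\xi)^2-C|h(y)|$. Taylor's formula gives
$$|h(y)|\ge t\,dh(\xi)+\tfrac{t^2}{2}\big(C^{-1}|\xi|^2-C\,dh(\xi)^2-C|h(y)|\big)-Ct^3|\xi|^2 .$$
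For a small fixed $t$ this yields $dh(\xi)-\frac12|dh(\xi)|\le C|h(y)|-C^{-1}|\xi|^2$. For either sign of $dh(\xi)$, (4) follows. ∎

### 2.2 Integration by parts

For $0\le P\in W^{1,1}(M)$ and a vector field $Z$, define the defect
$$\mathcal S_P(Z)=-\int\langle\nabla P,Z\rangle-\int P\operatorname{div}Z .$$
It is linear in $Z$. It records both the boundary term and the singular part of the divergence.

**Lemma 5.** Let $u$ be Lipschitz and semiconvex in the interior of $M$, with $\|\nabla u\|_\infty<r_0$. Let $\mathcal Z(x,p)\in T_xM$ be smooth for $x\in M$, $|p|\le r_0$, and let $\partial_p\mathcal Z$ have nonnegative symmetric part. Suppose $Z=\mathcal Z(x,\nabla u(x))$ satisfies $\langle Z,\nabla h\rangle\le C'|h|$ a.e. for some $C'$. Then $P\operatorname{div}Z$ is integrable and $\mathcal S_P(Z)\ge0$.

*Proof.* Let $\chi=\min\{1,(|h|/\epsilon-1)_+\}$, and approximate $u$ on the support of $\chi$ as in (F4). The functions
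$$\operatorname{div}\mathcal Z(x,\nabla u_j)=\operatorname{tr}(\partial_x\mathcal Z+\partial_p\mathcal Z\,\nabla^2u_j)$$
are uniformly bounded below and converge a.e. to $\operatorname{div}Z$. Integration by parts and Fatou's lemma give
$$\int\chi P\operatorname{div}Z\le-\int\chi\langle\nabla P,Z\rangle+\frac1\epsilon\int_{\epsilon<|h|<2\epsilon}P\langle Z,\nabla h\rangle .$$
The last term is at most $2C'\int_{|h|<2\epsilon}P$, which tends to $0$. Since $\operatorname{div}Z$ is bounded below, we may let $\epsilon\to0$. ∎

### 2.3 A matrix inequality

For a matrix with positive eigenvalues put
$$H(A)=\operatorname{tr}A-n-\log\det A\ge0 ,$$
and let $\omega(t)=\min(t,t^2)$. For symmetric $A>0$ and $t\ge0$,
$$\omega(|A-I|)\le CH(A),\qquad \epsilon t\le\gamma\,\omega(t)+\epsilon^2/\gamma\quad(0\le\epsilon\le\gamma).\tag{5}$$

For $a,b>0$ put
$$K(a,b)=a^{m-1}\theta\big(\log(b/a)\big),\qquad\theta(t)=\frac{e^{(m-1)t}-1}{m-1}-t\ge0,$$
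with $\theta=0$ when $m=1$. Write $\alpha=a^{m-1}$ and $\beta=b^{m-1}$. Direct substitution gives, for $r>0$,
$$(\alpha-\beta)\log(r/b)=K(a,b)+K(b,r)-K(a,r).\tag{6}$$
Also $(m-1)K(a,b)=\alpha\log(\alpha/\beta)-\alpha+\beta\ge(\sqrt\alpha-\sqrt\beta)^2$. Hence
$$|\alpha-\beta|^2\le CK(a,b)\qquad\text{when }\alpha,\beta\le C.\tag{7}$$

**Lemma 6.** There is $\delta>0$ with the following property. Let $y,z\in M$ with $d=d(y,z)\le\delta$. Let $(\Phi,\kappa)$ be either $(c,1)$ or $(\Psi,e^{2\lambda h(y)})$. Let $a,b,r>0$ with $\alpha,\beta\le C$. Suppose the symmetric matrices $X,Y$ satisfy
$$\begin{pmatrix}X&0\\0&Y\end{pmatrix}+\nabla^2\Phi(y,z)\ge0,\qquad\det(X+\nabla^2_{11}\Phi)=\frac rb\,|\det\nabla^2_{12}\Phi|.\tag{8}$$
Put $A=\kappa^{-1}(X+\nabla^2_{11}\Phi)$. Then for every symmetric $B>0$,
$$\frac{\alpha\operatorname{tr}(BX)+\beta\operatorname{tr}Y}{\kappa}\ge\alpha H(BA)+\frac{\beta\,\omega(|Y|)}{C}+\frac{K(a,b)}2-2\alpha H(B)-K(a,r)-Cd^2 .$$

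*Proof.* Dividing $X$, $Y$ and $\nabla^2\Phi$ by $\kappa$, we may take $\kappa=1$. Write
$$\nabla^2\Phi=\begin{pmatrix}\Phi_1&-Q\\-Q^T&\Phi_2\end{pmatrix}.$$
Each of $\Phi_1,\Phi_2,Q$ is $I+O(d)$. Moreover,
$$\operatorname{tr}(\Phi_1+\Phi_2-2Q)=O(d^2).\tag{9}$$
Indeed, at interior points this trace is $\sum_i\partial_t^2|_{t=0}\Phi(\exp_yte_i,\exp_zte_i)$, where $(e_i)$ is an orthonormal frame at $y$, transported to $z$. For each $t$, the function being differentiated vanishes on the diagonal together with its differential in $(y,z)$. So does the trace, up to the boundary by continuity. This proves (9).

By (8), $A>0$ and $\log\det A=\log(r/b)+O(d)$. Taking a Schur complement, $Y+\Phi_2=Q^TA^{-1}Q+Y_0$ with $Y_0\ge0$. Put $e=\operatorname{tr}\Phi_1-n=O(d)$. Then
$$\operatorname{tr}(BX)=H(BA)-H(B)+\log\det A-e+O(d\,|B-I|).$$
By (9), $\operatorname{tr}(QQ^T-I)=\operatorname{tr}\Phi_1+\operatorname{tr}\Phi_2-2n+O(d^2)$. Therefore
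$$\operatorname{tr}Y=H(A^{-1})-\log\det A+e+\operatorname{tr}Y_0+O(d\,|A^{-1}-I|+d^2).$$
Multiply these identities by $\alpha$ and $\beta$ and add. For small $\delta$, (5) gives
$$\begin{aligned}\alpha\operatorname{tr}(BX)+\beta\operatorname{tr}Y\ge{}&\alpha H(BA)-2\alpha H(B)+\beta\big(\tfrac12H(A^{-1})+\operatorname{tr}Y_0\big)\\&+(\alpha-\beta)\log(r/b)-Cd\,|\alpha-\beta|-Cd^2 .\end{aligned}$$
By (6) and (7), the second line is at least $\frac12K(a,b)-K(a,r)-Cd^2$. Finally $|Y|\le C(|A^{-1}-I|+d+\operatorname{tr}Y_0)$, so $\omega(|Y|)\le C(H(A^{-1})+d^2+\operatorname{tr}Y_0)$. ∎

## 3. Reduction to short displacements

Call $u,v$ *conjugate* if
$$u(x)=\max_{y\in M}\{-v(y)-c(x,y)\},\qquad v(y)=\max_{x\in M}\{-u(x)-c(x,y)\}.$$
Call $(x,y)$ a *contact pair* if $u(x)+v(y)+c(x,y)=0$. Since $u(y)+v(y)\ge0$, every contact pair satisfies
$$c(x,y)\le u(y)-u(x).\tag{10}$$
Let $\Upsilon(t)=e^t$ if $m=1$, and $\Upsilon(t)=((m-1)t_+/m)^{1/(m-1)}$ if $m>1$. For a probability density $\eta$ and a smooth $\psi$, let $\mathsf J_\psi\eta$ be the unique minimizer of the strictly convex functional $\int(U(\rho)+\psi\rho)+\mathcal T_c(\rho,\eta)/\tau$.

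**Lemma 7.** Let $\rho=\mathsf J_\psi\eta$. There are conjugate $u,v$ such that the optimal plans from $\rho$ to $\eta$ are concentrated on contact pairs and $\rho=\Upsilon(u/\tau-\psi)$. Moreover:

(i) Both $u/\tau$ and $U'(\rho)+\psi$ are at most $\operatorname{ess\,sup}(U'(\eta)+\psi)$.

(ii) If $m>1$, then $u/\tau\ge\min\psi$. If $m=1$, then $u/\tau\ge\operatorname{ess\,inf}(\log\eta+\psi)$.

(iii) If $m=1$, then $\|\mathsf J_\psi\eta-\mathsf J_\psi\tilde\eta\|_1\le\|\eta-\tilde\eta\|_1$.

*Proof.* Put $u^c(y)=\max_x\{-u(x)-c(x,y)\}$. Then $\mathcal T_c(\rho,\eta)$ is the maximum of $-\int u\rho-\int u^c\eta$ over a fixed compact convex set of Lipschitz functions $u$. This expression is concave and continuous in $u$. By the minimax theorem there is a maximizer $u$ for which $\rho$ minimizes $\int U(\rho)+(\psi-u/\tau)\rho$ among probability densities. After adding a constant to $u$, this says $\rho=\Upsilon(u/\tau-\psi)$.

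If $m>1$, replace $u$ by $\max(u,\tau\min\psi)$. This leaves $u$ unchanged on $\{\rho>0\}$ and does not increase $u^c$. Then, for any $m$, put $v=u^c$ and replace $u$ by the conjugate of $v$. This can only lower $u$, preserves constant lower bounds, and by optimality leaves $u$ unchanged on $\{\rho>0\}$. The formula for $\rho$ survives both changes.

(i) Let $\Omega$ be the open set where $u/\tau$ exceeds the stated bound. Then $\rho>\eta$ a.e. on $\Omega$. But (10) gives $\rho(\Omega)\le\eta(\Omega)$, so $\Omega$ is empty. The second bound follows because $U'(\rho)+\psi$ equals $u/\tau$ if $m=1$, and $\max(u/\tau,\psi)$ if $m>1$.

(ii) For $m>1$ this holds by construction. For $m=1$, argue as in (i) with a sublevel set.

(iii) Let $\Omega=\{u>\tilde u\}=\{\rho>\tilde\rho\}$ and $\Omega'=\{v<\tilde v\}$. For a contact pair of $(u,v)$, $x\in\Omega$ implies $y\in\Omega'$. For a contact pair of $(\tilde u,\tilde v)$, $y\in\Omega'$ implies $x\in\Omega$. Hence $\rho(\Omega)-\tilde\rho(\Omega)\le\eta(\Omega')-\tilde\eta(\Omega')$. ∎

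Since $M$ is bounded, in proving (3) we may assume that $\tau$ is small and that $I(\rho_0)\le\tau^{-2}$.

Put $V_k=V[\rho_k]$. Comparing $\rho_k$ with $(1-\epsilon)\rho_k+\epsilon\rho$ in (1) and letting $\epsilon\to0$ shows that $\rho_k=\mathsf J_{V_k}\rho_{k-1}$. Comparing with $\rho_{k-1}$ gives
$$\sum_k\mathcal T_c(\rho_k,\rho_{k-1})\le\tau\,(F(\rho_0)-\min F).\tag{11}$$
By Cauchy–Schwarz,
$$\sum_{k\tau\le t_*}\|V_k-V_{k-1}\|_\infty\le C\sqrt{F(\rho_0)-\min F}.\tag{12}$$

If $m>1$, then $F(\rho_0)\le C$, and we set $\sigma_0=\rho_0$.

If $m=1$, the Sobolev inequality for $\sqrt{\rho_0}$ gives $\|\rho_0\|_q\le C(1+I(\rho_0))$ for some $q>1$. By Jensen's inequality,
$$F(\rho_0)\le C\log(2+I(\rho_0)).\tag{13}$$
Let $\sigma_0$ be the normalization of $\max\{\tau^\ell,\min(\rho_0,\tau^{-\ell})\}$. For a large fixed $\ell$, we have $\|\sigma_0-\rho_0\|_1\le\tau^2$ and $I(\sigma_0)\le2I(\rho_0)$.

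In both cases define $\sigma_k=\mathsf J_{V_k}\sigma_{k-1}$, with potentials $u_k,v_k$. Thus $\sigma_k=\rho_k$ if $m>1$. By Lemma 7(iii),
$$W_2(\sigma_k,\rho_k)\le C\tau,\qquad\|V_k-V[\sigma_k]\|_{C^1}\le C\tau .\tag{14}$$
Iterating Lemma 7(i)–(ii) and using (12) and (13), we get for $k\tau\le t_*$
$$\sigma_k^{m-1}\le C,\qquad\operatorname{osc}u_k\le C\tau\log(1/\tau).$$

By (10), all contact pairs of $(u_k,v_k)$ are as close to the diagonal as we wish once $\tau$ is small. Hence $u_k$ and $v_k$ are $C$-semiconvex, with uniformly small gradients. From now on only the values of $c$ near the diagonal matter. We extend $c$ smoothly to a neighbourhood in $N\times N$ of the diagonal of $M$.

Finally, $\sigma_k^m$ is Lipschitz for $k\ge1$, and $p_k=\nabla u_k$ satisfies
$$\sigma_k\,p_k=\tau(\nabla\sigma_k^m+\sigma_k\nabla V_k).\tag{15}$$
We use (15) with $k=0$ as the definition of $p_0$.

## 4. Dissipation of the Fisher information

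Fix $k\ge1$, and write $\rho=\sigma_k$, $\eta=\sigma_{k-1}$, $u=u_k$, $v=v_k$, $p=\nabla u(x)$ and $X=\nabla^2u(x)$.

For $x\in M$ and $|p|\le r_0$, with $r_0$ small and fixed, let $G(x,p)\in N$ be the solution $y$ near $x$ of $p+\nabla_xc(x,y)=0$. The map $G$ is smooth, and $G(x,p)=\exp_x(p+O(|p|^2))$.

Almost every $x\in M$ has a unique contact partner $T(x)=G(x,\nabla u(x))\in M$. Likewise almost every $y$ has a unique partner. So $T_\#\rho=\eta$, the map $T$ is $\rho$-a.e. injective, and $\rho$-a.e.
$$d(x,Tx)\asymp|p|,\qquad\nabla v(Tx)=-p+O(|p|^2).$$
Put
$$B_1=X+\nabla^2_{11}c(x,Tx),\qquad\alpha=\rho(x)^{m-1}.$$
Then $DT=-(\nabla^2_{12}c)^{-1}B_1$. The function $u+v+c$ is minimal at contact pairs. Together with (F1), this shows that (8) holds $\rho$-a.e. at $(x,Tx)$, with $\Phi=c$, $Y=\nabla^2v(Tx)$, $r=\rho(x)$ and $b=\eta(Tx)$. In particular $B_1>0$.

To handle the boundary, set
$$\mathcal Z(x,p)=p-L|p|^2\nabla h(x),\qquad Z_u=\mathcal Z(\cdot,\nabla u),\qquad Z_v=\mathcal Z(\cdot,\nabla v).$$
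We have $\langle p,\nabla h\rangle=h(Tx)-h(x)+O(|p|^2)$ and $h(Tx)\le0$. So for a large fixed $L$,
$$\langle Z_u,\nabla h\rangle(x)\le C|h(x)|-|h(Tx)|-|p|^2\quad\text{a.e. on }M.\tag{16}$$
In the same way $\langle Z_v,\nabla h\rangle\le C|h|$. Decrease $r_0$ so that the symmetric part of $\partial_p\mathcal Z$ is at least $I/2$. Then Lemma 5 applies to $Z_u$ and $Z_v$.

Define the nonnegative quantities
$$\mathsf e(x)=\alpha H(B_1)+K(\rho(x),\eta(Tx)),$$
$$\mathcal A_k=\int|p_k|^2\sigma_k,\qquad\mathcal Q_k=\frac1{\tau^2}\int|p|^4\rho,\qquad\mathcal D_k=\mathcal S_{\rho^m}(Z_u)+\int\mathsf e\,\rho .$$

**Proposition 8.** We have
$$\max_{k\tau\le t_*}\mathcal A_k+\tau\sum_{1\le k\le t_*/\tau}(\mathcal D_k+\mathcal Q_k)\le C\tau^2(1+I(\rho_0)).$$

*Proof.* **Step 1: the second-order terms.** Let $\beta=\eta(Tx)^{m-1}$. Since $\mathcal S_{\eta^m}(Z_v)\ge0$,
$$\mathcal S_{\rho^m}(Z_u)+\int\big[\alpha\operatorname{div}Z_u+\beta(\operatorname{div}Z_v)\circ T\big]\rho\le-\int\langle\nabla\rho^m,Z_u\rangle-\int\langle\nabla\eta^m,Z_v\rangle .\tag{17}$$
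The bracket is at least
$$\alpha\operatorname{tr}X+\beta\operatorname{tr}Y-C|p|(\alpha|X|+\beta|Y|)-C|p|^2 .$$
Apply Lemma 6 with $B=I$ and $a=r=\rho(x)$, so that $A=B_1$. Since $|p|$ is small and $|X|\le|B_1-I|+C|p|$, (5) absorbs the terms in $|X|$ and $|Y|$. So the bracket is at least $\frac12\mathsf e-C|p|^2$.

In the right side of (17) insert (15), together with $Z_u=p+O(|p|^2)$ and $Z_v\circ T=-p+O(|p|^2)$. The terms containing $p_k$ and $p_{k-1}$ give
$$-\frac1\tau\int\big[\langle p,Z_u\rangle+\langle p_{k-1},Z_v\rangle\circ T\big]\rho\le\frac{\mathcal A_{k-1}-\mathcal A_k}{2\tau}+\frac C\tau\int|p|^3\rho .$$
By (14), $\|\nabla V_k-\nabla V_{k-1}\|_\infty\le C(\sqrt{\mathcal A_k}+\tau)$. So the terms containing the potentials give at most $C(\mathcal A_k+\tau^2)$. Thus $\mathcal D_k$ is finite, and
$$\frac12\mathcal D_k\le\frac{\mathcal A_{k-1}-\mathcal A_k}{2\tau}+C\sqrt{\mathcal A_k\mathcal Q_k}+C(\mathcal A_k+\tau^2).\tag{18}$$

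**Step 2: the quartic term.** We have $\partial_p(|p|^2\mathcal Z)=|p|^2I+2p\otimes p+O(|p|^3)$. For small $r_0$ its symmetric part lies between $0$ and $C|p|^2I$. So Lemma 5 applies to $|p|^2Z_u$.

Since $B_1>0$, the least eigenvalue of $X$ is at least $-\min(1,|B_1-I|)-C|p|$. By (5),
$$\operatorname{div}(|p|^2Z_u)\ge-C|p|^2\big(\sqrt{H(B_1)}+|p|\big)\qquad\rho\text{-a.e.}$$
Using (15) and then Lemma 5,
$$\frac12\int|p|^4\rho\le\tau\int\langle\nabla\rho^m+\rho\nabla V_k,|p|^2Z_u\rangle\le C\tau\int|p|^2\big(\alpha\sqrt{H(B_1)}+|p|\big)\rho .$$
As $\alpha\le C$, Cauchy–Schwarz gives $\mathcal Q_k\le C(\mathcal D_k+\mathcal A_k)$.

**Step 3: summation.** Inserting this in (18) yields
$$\mathcal A_k+\tfrac\tau2\mathcal D_k\le\mathcal A_{k-1}+C\tau(\mathcal A_k+\tau^2).$$
Since $\mathcal A_0\le C\tau^2(1+I(\rho_0))$, the discrete Gronwall lemma finishes the proof. ∎

## 5. Proof of Theorem 1

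### 5.1 The interpolating curve

Keep the notation of Section 4. For $s\in[0,1]$, let $G_s(x,p)$ be the point at time $s$ on the short $\hat g$-geodesic from $x$ to $G(x,p)$. Put
$$T_s(x)=G_s(x,\nabla u(x)),\qquad\mu_{(k-s)\tau}=(T_s)_\#\rho .$$
By Lemma 4, $T_s(x)\in M$. Doing this for each $k$ gives a Lipschitz curve $\mu_t$ of probability measures on $M$, with $\mu_{k\tau}=\sigma_k$.

Let $J=s^{-1}\partial_pG_s$. Since $G_0=x$, the map $J$ is smooth in $(s,x,p)$ up to $s=0$. It is the identity at $p=0$. Uniformly in $s$,
$$J=I+O(|p|),\qquad\partial_sG_s=Jp+O(|p|^2).\tag{19}$$
Let $B$ be the symmetric part of $DT_s\,J^T$. This is the diffusion matrix of the interpolation.

**Lemma 9.** Let $0<s<1$. Then $\mu=(T_s)_\#\rho$ has a density, and $\rho$-a.e. we have $B>0$ and
$$\alpha H(B)+K(\rho(x),\mu(T_sx))\le C(\mathsf e(x)+|p|^2).$$

*Proof.* **Injectivity.** Suppose $T_sx=T_sx'$, and let $y=Tx$, $y'=Tx'$. In $\hat g$-normal coordinates centred at $T_sx$, we have $y-y'=-\frac{1-s}{s}(x-x')$. Since both pairs are contact pairs,
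$$0\le c(x,y')+c(x',y)-c(x,y)-c(x',y')=(x-x')\cdot\bar Q\,(y-y').$$
Here $\bar Q$ is an average of $-c_{xy}$ near the centre, so it has positive definite symmetric part. Hence $x=x'$.

**The Jacobian.** Let $\Sigma_s=J^{-1}\partial_xG_s$, where $\partial_x$ is taken with $p$ parallel. This matrix is smooth in $(s,x,p)$ and equals $I$ at $p=0$, so $\Sigma_s=\Sigma_1+O((1-s)|p|)$. Differentiating $p+\nabla_xc(x,G)=0$ gives $\Sigma_1=\nabla^2_{11}c$. With $B_s=sB_1+(1-s)I$, we get
$$DT_s=J(\Sigma_s+sX)=J\big(B_s+(1-s)O(|p|)\big).$$
Since $B_s\ge(1-s)I$, it follows that $B>0$, that $B=B_s+O(|p|\,|B_s|)$, and that
$$\log\det B=\log\det B_s+O(|p|),\qquad\log\det DT_s=\log\det B_s+O(|p|).\tag{20}$$
By (F1), $\mu$ has a density.

**The bound on $H(B)$.** If $|B_1-I|\le\frac12$, then $H(B)\le C|B-I|^2\le C(H(B_1)+|p|^2)$. Otherwise $1+|B_1|\le CH(B_1)$. In that case (20) and the convexity of $H$ give $H(B)\le H(B_s)+C(1+|B_s|)\le CH(B_1)$.

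**The bound on $K$.** We may assume $m>1$. Put $t_s=-\log\det B_s$. By (F1) and (20),
$$\log\frac{\mu(T_sx)}{\rho(x)}=t_s+O(|p|),\qquad\log\frac{\eta(Tx)}{\rho(x)}=t_1+O(|p|).$$
Concavity of $\log\det$ gives $-C|B_1-I|\le t_s\le st_1$. The function $\theta$ increases on $[0,\infty)$, and $\theta(-t)\le C\omega(t)$ for $t\ge0$. Hence $\theta(t_s)\le\theta(t_1)+CH(B_1)$. Also $\theta(t+\epsilon)\le C(\theta(t)+\epsilon^2)$ for all $t$ and all $|\epsilon|\le1$. Applying this twice and multiplying by $\alpha$ gives the claim. ∎

### 5.2 The error estimate

Let $\mathcal E(t)=\mathcal T_\Psi(\mu_t,\nu_t)\asymp W_2^2(\mu_t,\nu_t)$. This function is absolutely continuous. We show that for a.e. $t=(k-s)\tau$ with $0<s<1$,
$$\mathcal E'(t)\le C\big(\mathcal E(t)+\mathcal D_k+\mathcal Q_k+\mathcal A_k+\tau^2\big).\tag{21}$$

**Step 1: the derivative.** Let $f,\tilde f$ be $\Psi$-conjugate Kantorovich potentials for $(\mu_t,\nu_t)$. Thus $f(y)+\tilde f(z)+\Psi(y,z)\ge0$, with equality on the optimal plan. Lemma 4 applies to both potentials.

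For $\rho$-a.e. $x$, put $y=T_sx$, let $z$ be the image of $y$ under the optimal map, and write $d=d(y,z)$. By (F2), $\Psi$ is smooth near $(y,z)$, and
$$\nabla f(y)=-\nabla_1\Psi=O(d),\qquad\nabla\tilde f(z)=-\nabla_2\Psi=O(d),\qquad\int d^2\rho\le C\mathcal E(t).$$

Represent $\nu$ by a random curve as in (F3). This is an absolutely continuous curve in an $L^2$ space, so it is differentiable in $L^2$ at a.e. $t$. At such a time, couple it with the curves $t'\mapsto T_{k-t'/\tau}(x)$ so that the coupling is optimal at time $t$. The expected value of $\Psi$ bounds $\mathcal E(t')$ from above, with equality at $t'=t$. Differentiating from the right gives
$$\mathcal E'(t)\le\frac1\tau\int\langle\nabla f(y),\partial_sT_s\rangle\rho+\int\langle\nabla\tilde f,\nabla\nu_t^m+\nu_t\nabla V[\nu_t]\rangle .$$

Put $\Xi(x)=J^T\nabla f(y)$. By (19) and (15), the first term is at most
$$\int\langle\Xi,\nabla\rho^m+\rho\nabla V_k\rangle+\frac C\tau\int d\,|p|^2\rho .$$
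The last term here is at most $C(\mathcal E+\mathcal Q_k)$.

For the drift terms, note that $\nabla_1\Psi+\nabla_2\Psi=O(d^2)$ near the diagonal. Hence, whether or not $d$ is small,
$$\langle\Xi,\nabla V_k\rangle(x)+\langle\nabla\tilde f,\nabla V[\nu_t]\rangle(z)\le Cd\big(d+|p|+\|\nabla V_k-\nabla V[\nu_t]\|_\infty\big).$$
By (14), the last norm is at most $C(\tau+\sqrt{\mathcal A_k}+\sqrt{\mathcal E})$. Lemma 5 with $\mathcal Z(x,p)=p$, together with (4), gives $\int\langle\nabla\tilde f,\nabla\nu_t^m\rangle\le-\int\nu_t^m\Delta\tilde f$. Therefore
$$\mathcal E'(t)\le\int\langle\Xi,\nabla\rho^m\rangle-\int\nu_t^m\Delta\tilde f+C(\mathcal E+\mathcal Q_k+\mathcal A_k+\tau^2).\tag{22}$$

**Step 2: integrating $\Xi$ by parts.** Smooth $f$ on a fixed neighbourhood of $M$ in $N$ as in (F4). Then $|\nabla f_j|\le C$ and $\nabla^2f_j\ge-C$. By Jensen's inequality, $f_j$ satisfies (4) on $M$ up to an additive error $\epsilon_j\to0$. Put
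$$\Xi_j(x,p)=J^T\nabla f_j(G_s(x,p)).$$
Then $\partial_p\Xi_j=sJ^T\nabla^2f_j\,J+O(1)$ has symmetric part at least $-C$.

Now evaluate at $p=\nabla u(x)$. We have $h(y)=(1-s)h(x)+sh(Tx)+O(|p|^2)$. So, a.e. on $M$,
$$\begin{aligned}\langle\Xi_j,\nabla h\rangle(x)&\le C|h(y)|-C^{-1}|\nabla f_j(y)|^2+C|p|\,|\nabla f_j(y)|+\epsilon_j\\&\le C\big(|h(x)|+|h(Tx)|+|p|^2\big)+\epsilon_j .\end{aligned}$$
Compare this with (16). For a large constant $\Lambda$, independent of $j,s,k$ and $\tau$, the field $\Xi_j+\Lambda\mathcal Z-\epsilon_j\nabla h$ satisfies both hypotheses of Lemma 5. Here $\mathcal Z$ is the map defined in Section 4. By linearity of the defect,
$$\int\langle\Xi_j,\nabla\rho^m\rangle\le-\int\rho^m\operatorname{div}\Xi_j+\Lambda\,\mathcal S_{\rho^m}(Z_u)+o(1).$$

The covariant derivative of $x\mapsto J(x,\nabla u(x))$ is $O(|p|+|X|)$, because $J(x,0)$ is the identity. So the chain rule gives
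$$\operatorname{div}\Xi_j=\operatorname{tr}\big(B\,\nabla^2f_j(y)\big)+O\big(|\nabla f_j(y)|(|p|+|X|)\big).$$
On $\{\rho>0\}$ this is at least $-C(1+|X|)$, which is $\rho^m$-integrable since $\mathcal D_k<\infty$. As $\mu_t$ has a density, $\nabla f_j(y)$ and $\nabla^2f_j(y)$ converge for $\rho$-a.e. $x$. Also $\nabla\rho^m=0$ a.e. on $\{\rho=0\}$. By (5),
$$\alpha\,d\,(|p|+|X|)\le C(d^2+|p|^2+\mathsf e).$$
Dominated convergence and Fatou's lemma now give
$$\int\langle\Xi,\nabla\rho^m\rangle\le-\int\alpha\operatorname{tr}\big(B\,\nabla^2f(y)\big)\rho+C(\mathcal E+\mathcal D_k+\mathcal A_k).\tag{23}$$

**Step 3: the second-order terms.** Put $\beta=\nu_t(z)^{m-1}$. We claim that $\rho$-a.e.
$$-\alpha\operatorname{tr}\big(B\,\nabla^2f(y)\big)-\beta\,\Delta\tilde f(z)\le C\big(\alpha H(B)+K(\rho(x),\mu_t(y))+d^2\big).\tag{24}$$

If $d\le\delta$, apply Lemma 6 with $\Phi=\Psi$, the matrices $\nabla^2f(y)$ and $\nabla^2\tilde f(z)$, and
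$$a=\rho(x),\qquad r=\mu_t(y),\qquad b=\nu_t(z).$$
Condition (8) holds by (F2) and because $f+\tilde f+\Psi$ is minimal at the interior point $(y,z)$.

If $d>\delta$, semiconvexity bounds the left side of (24) by $C(\alpha\operatorname{tr}B+1)$. This is at most $C(\alpha H(B)+d^2)$.

By Lemma 9, the integral of the right side of (24) against $\rho$ is at most $C(\mathcal D_k+\mathcal A_k+\mathcal E)$. With (22) and (23), this proves (21).

Gronwall's lemma and Proposition 8 give
$$\mathcal E(k\tau)\le C\big(\mathcal E(0)+\tau^2(1+I(\rho_0))\big).$$
By (14), this is (3).

### 5.3 Existence and uniqueness

Let $I(\rho_0)<\infty$, and run the scheme up to time $t_*+1$. Proposition 8 does not involve $\nu$. It shows that $I(\sigma_k)$ and $W_2(\sigma_k,\sigma_{k-1})/\tau$ are bounded uniformly in $\tau$.

By the Arzelà–Ascoli and Rellich theorems, a subsequence of the piecewise constant interpolants converges in $L^1$, at every time, to a $W_2$-Lipschitz curve $\nu$ with $\nu_0=\rho_0$ and $\nu^{m-1}\le C$. The $m$-th powers also converge in $L^1$. Their gradients converge weakly in $L^1$, because $\int_\Omega|\nabla\sigma_k^m|\le(I(\sigma_k)\,\sigma_k(\Omega))^{1/2}$ for every Borel set $\Omega$. By lower semicontinuity $I(\nu_t)$ is bounded.

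For smooth $\phi$, (15) gives
$$\int\phi\,(\sigma_k-\sigma_{k-1})=-\tau\int\langle\nabla\phi,\nabla\sigma_k^m+\sigma_k\nabla V_k\rangle+O(\|\phi\|_{C^2}\mathcal A_k).$$
Summing and passing to the limit shows that $\nu$ solves (2). Uniqueness follows by letting $\tau\to0$ in (3). ∎

## 6. Proof of Corollary 2

The first estimate follows from Theorem 1 on $[0,1]$, the second estimate with $t_0=1$, and (13). We prove the second. Constants may now depend on $t_0$, and we may assume $\tau\le t_0/8$.

Let $P_t$ be the Neumann semigroup of $\mathcal L=\Delta-\langle\nabla V,\nabla\cdot\rangle$, and let $S_t$ be its adjoint, so that $\nu_t=S_t\rho_0$. Put $\mathcal T_i=\mathcal T_c(\rho_i,\rho_{i-1})$. By (11), $\sum_i\mathcal T_i\le\tau E_0$.

By Lemma 7, $\rho_i=e^{u/\tau-V}$ with $u$ a $C$-Lipschitz potential. For almost every pair $(x,y)$ in an optimal plan,
$$|\nabla u(x)|\le Cd(x,y),\qquad|\phi(y)-\phi(x)-\langle\nabla\phi,\nabla u\rangle(x)|\le C\|\nabla\phi\|_{C^1}c(x,y).$$
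Near the diagonal these bounds follow from $\nabla u=-\nabla_xc$, and elsewhere they are trivial. Hence $I(\rho_i)\le C(1+\mathcal T_i/\tau^2)$. For $\phi$ satisfying the Neumann condition, we also get
$$\Big|\int\phi\,(\rho_i-\rho_{i-1})-\tau\int\rho_i\,\mathcal L\phi\Big|\le C\|\nabla\phi\|_{C^1}\mathcal T_i .\tag{25}$$

Let $k\tau\ge t_0$. By the pigeonhole principle there is $j$ with $(k-j)\tau\in[t_0/4,t_0/2]$ and $\mathcal T_j\le C\tau^2E_0$. Theorem 1, started at $\rho_j$, gives
$$W_2(\rho_k,S_{(k-j)\tau}\rho_j)\le C\tau\sqrt{E_0}.$$

Now let $\|\phi\|_1\le1$. Parabolic regularity and the spectral gap give $\|\nabla P_t\phi\|_{C^3}\le Ce^{-t/C}$ for $t\ge t_0/4$. Put $\phi_i=P_{(k-i)\tau}\phi$ for $0\le i\le j$. By (25) and Taylor's formula in time,
$$\Big|\int\phi_i\rho_i-\int\phi_{i-1}\rho_{i-1}\Big|\le Ce^{-(k-i)\tau/C}(\mathcal T_i+\tau^2).$$
Summing over $i\le j$ gives $\|S_{(k-j)\tau}\rho_j-\nu_{k\tau}\|_\infty\le CE_0\tau$.

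Both densities are at least $1/C$, by positivity of the heat kernel. For such densities $W_2$ is at most $C$ times the $L^2$ distance: interpolate linearly, and take as flux the gradient of the solution of the corresponding Neumann problem. The triangle inequality finishes the proof. ∎

## 7. Proof of Theorem 3

The notation in this section is independent of the earlier sections. We first work with step size $1$. The gradient lines of $V$ will be horizontal, but a slanted ridge in the metric pushes the proximal sequence sideways.

**The surface.** Let $\zeta$ be smooth, with $0\le\zeta'\le1$, $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[2,\infty)$. Put
$$\vartheta(a)=\zeta(a+3),\qquad\chi(a)=\int_{-\infty}^a\vartheta,\qquad L=2000,\qquad\delta=\frac1{L\sqrt{k+5}} .$$
On $\mathbb R^2$ with coordinates $(a,b)$, define $V=-a$ and $g=E\,da^2+G\,db^2$, where
$$E=1+\delta^2\Big(L^2\chi(a)+L\vartheta(a)\big(1-\zeta(b-a)\big)\Big),\qquad G=\delta^2\big(1+\zeta(b-a)\big).$$
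Then $E\ge1$ and $G\ge\delta^2$, and all derivatives of $E$ and $G$ of positive order are bounded. So $g$ is complete with bounded curvature, and $|\nabla V|\le1$. Also $E\le2$ on $\{a\le k+1\}$.

The Hessian of $V$ is
$$\nabla^2V=\frac1{2E}\begin{pmatrix}E_a&E_b\\E_b&-G_a\end{pmatrix},$$
with $E_a\ge\delta^2L^2\vartheta$, $E_b=-\delta^2L\vartheta\zeta'$ and $-G_a=\delta^2\zeta'$, where $\zeta'=\zeta'(b-a)$. Since $0\le\vartheta\zeta'\le1$, this matrix is nonnegative. So $V$ is convex. The coordinate $b$ is constant along its gradient flow.

**Claim.** Suppose $0\le a_0\le k$ and $b_0\ge a_0-1$. Then every minimizer $(a_1,b_1)$ of $V+\frac12d^2(\cdot,(a_0,b_0))$ satisfies
$$\tfrac14\le a_1-a_0\le1,\qquad b_1\ge a_1-1 .$$

*Proof.* A minimizing geodesic $(a(s),b(s))$ from $(a_0,b_0)$ to $(a_1,b_1)$ minimizes
$$\mathcal J=\frac12\int_0^1(E\dot a^2+G\dot b^2)\,ds-(a(1)-a_0)$$
among Lipschitz paths starting at $(a_0,b_0)$. Its final velocity is $-\nabla V=(1/E,0)$. So its squared speed is $1/E(a_1,b_1)\le1$, and $|\dot a|\le1$. The competitor $(a_0+s/2,b_0)$ gives $\mathcal J\le-\frac14$. Hence $\frac14\le a_1-a_0\le1$.

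The function $b$ is nondecreasing. Otherwise, since $E_b\le0$, replacing $b$ by its running maximum would strictly lower $\mathcal J$. So if $b(s)>a(s)$ for some $s$, then $b_1\ge b(s)>a(s)\ge a_1-1$, as required.

It remains to exclude that the path stays in $\{b\le a\}$. There $E_b=G_b=0$, so $G\dot b$ is constant, and it vanishes at $s=1$. Thus $b\equiv b_0$ and $\dot a^2\ge\frac14$. Keep $a(s)$, and replace $b$ by $b_0+8s$. This does not increase $E$. For $s\ge\frac12$ the new path has $b-a\ge2$ and $\vartheta(a)=1$, so $E$ drops by $\delta^2L$. Therefore $2\mathcal J$ changes by at most $128\delta^2-L\delta^2/8<0$, a contradiction. ∎

**Part (a).** Start anywhere in $[0,1]^2$. By the claim, after $k$ steps $b\ge k/4-1$, while the flow stays in $\{b\le1\}$. The distance between these two sets is at least
$$\delta(k/4-2)\ge\frac{\sqrt k}{12L}.$$
Replace $(g,V)$ by $(g/k^2,V/k)$. This preserves convexity and $|\nabla V|$. It turns step size $1$ into $\tau=1/k$, and time $k$ into time $1$. The distance becomes at least $\sqrt\tau/(12L)$.

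**Part (b).** Work on the rescaled surface; constants may depend on $k$. Fix a probability density $\rho_0$ with $\sqrt{\rho_0}\in C_c^\infty((0,1)^2)$. Let $\rho_j^\epsilon$ and $\nu^\epsilon_t$ be the JKO scheme and the gradient flow of
$$F_\epsilon(\rho)=\epsilon\int\rho\log\rho+\int V\rho .$$

After the change of variable $a\mapsto\int_0^a(1+\delta^2L^2\chi)^{1/2}$, the surface is bi-Lipschitz to the Euclidean plane. So balls of radius $r$ have volume comparable to $r^2$. Also $\int\rho\log\rho\ge-C(1+M_2(\rho))$, where $M_2$ is the second moment.

Put
$$\Gamma(x,y)=V(x)+\frac{d^2(x,y)}{2\tau}-\min_{x'}\Big\{V(x')+\frac{d^2(x',y)}{2\tau}\Big\}.$$
This function is continuous and nonnegative, and $\Gamma\ge d^2/4\tau-C$. The optimal plan $\pi_j^\epsilon$ of step $j$ minimizes $\int\Gamma\,d\pi$ plus $\epsilon$ times the entropy of the first marginal, among plans with second marginal $\rho^\epsilon_{j-1}$.

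Compare it with the plan that spreads each $y$ uniformly over the ball of radius $\epsilon$ about a measurably chosen zero of $\Gamma(\cdot,y)$. This gives
$$\int\Gamma\,d\pi_j^\epsilon\le C\epsilon\big(\log(1/\epsilon)+M_2(\rho_j^\epsilon)\big).$$
The lower bound on $\Gamma$ gives
$$M_2(\rho_j^\epsilon)\le C\Big(1+M_2(\rho_{j-1}^\epsilon)+\int\Gamma\,d\pi_j^\epsilon\Big).$$
By induction on $j\le k$, the second moments stay bounded and $\int\Gamma\,d\pi_j^\epsilon\to0$ as $\epsilon\to0$. So every narrow limit of the plans is concentrated on $\{\Gamma=0\}$. By the claim, every narrow limit of $\rho_k^\epsilon$ is concentrated on $\{b\ge k/4-1\}$.

On the other hand, $\nu_1^\epsilon$ is the law at time $1$ of the diffusion with generator $\epsilon\Delta-\langle\nabla V,\nabla\cdot\rangle$. By the standard small noise limit, it converges narrowly to the image of $\rho_0$ under the gradient flow, which lies in $\{b\le1\}$. Hence, for small $\epsilon$,
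$$W_2(\rho_k^\epsilon,\nu_1^\epsilon)\ge\frac{\sqrt\tau}{24L},\qquad\epsilon\,\mathrm{Ric}+\nabla^2V\ge-g,\qquad\|\epsilon\nabla\log\rho_0+\nabla V\|_{L^2(\rho_0)}\le2 .$$

Finally replace $(g,V)$ by $(g/\epsilon,V/\epsilon)$. The same measures are now the JKO scheme and the flow of $\int\rho\log\rho+\int V\rho$, and $\mathrm{Ric}+\nabla^2V\ge-g$. Both the error and the initial slope are multiplied by $\epsilon^{-1/2}$. This proves (b), and the theorem holds with $c_*=1/(72L)$. ∎
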